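\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Oo}{\mathcal O}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\bP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tZ}{\widetilde{\mathcal Z}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\sM}{\mathsf M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\kb}{\bar\kappa}
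\newcommand{\Lf}{L^\flat}
\newcommand{\dt}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[The Kudla--Rapoport conjecture at every ramified prime]{The Kudla--Rapoport conjecture for Kr\"amer models at every ramified prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local arithmetic Siegel--Weil formula for the Kr\"amer model of signature $(n-1,1)$, for every $n$, every ramified quadratic extension of $p$-adic fields and every unimodular lattice. The new case is $p=2$. The correction terms obey the rule that He, Shi and Yang proposed for odd $p$. We also obtain an explicit formula for the intersection numbers. The main geometric input is an exact formula for the Fourier transform of the degrees of special divisors on a vertical curve.
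\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kudla's program \cite{Ku} predicts that arithmetic degrees of special cycles on Shimura varieties are Fourier coefficients of derivatives of Eisenstein series. At a finite prime this comes down to an identity between intersection numbers on a Rapoport--Zink space and derivatives of local densities. For unitary groups at a good inert prime, the identity was conjectured by Kudla and Rapoport \cite{KR} and proved by Li and Zhang \cite{LZ1}. At a ramified prime, Li and Liu \cite{LL} treated the exotic smooth model in even dimension. For the Kr\"amer model, Shi \cite{Sh} and He, Shi and Yang \cite{HSY1} settled the case $U(1,1)$, where a correction term appears. A conjecture for all $n$ was formulated in \cite{HSY2} and proved by He, Li, Shi and Yang \cite{HLSY}.

All of these results assume that $p$ is odd. Moduli spaces and local models at wildly ramified primes are studied in \cite{Ki,BH,Y}. At such primes the Kr\"amer model is in general not regular, and its generic fiber mixes several isometry classes of unimodular lattices. In this paper we prove the conjecture with no assumption on $p$, separately for each class. We now fix notation and state the results.

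Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, with residue field $\mathbb F_q$ and quadratic character $\chi$. Choose a uniformizer $\pi$ of $F$ and put
\[
\pi_0=\pi\bar\pi,\qquad \delta=\pi-\bar\pi,\qquad d=\ord_\pi\delta .
\]
Then $\delta$ generates the different, and $d=1$ exactly when $p$ is odd. Hermitian lattices $(L,h)$ are always nondegenerate. We write $Q(x)=h(x,x)$, $L^\sharp$ for the dual lattice, and $\fn(L)$ for the fractional ideal of $F_0$ generated by $Q(L)$. The sign of a lattice or space of rank $m$ is $\chi(L)=\chi((-1)^{m(m-1)/2}\det L)$. We call $L$ integral if $L\subset L^\sharp$ and unimodular if $L=L^\sharp$. The type of an integral lattice is the corank of $h$ modulo $\pi$.

Let $\breve F$ be the completed maximal unramified extension of $F$, with residue field $\kb$. Let $\cY$ be the Lubin--Tate group of $F$ over $\Oo_{\breve F}$, with a principal polarization as a strict $\Oo_{F_0}$-module, and let $\bY$ be its special fiber. Fix a supersingular strict $\Oo_{F_0}$-module $\bX$ over $\kb$ of dimension $n\ge1$ and relative height $2n$, with an $\Oo_F$-action and a principal polarization whose Rosati involution induces the conjugation. The Kr\"amer model $\cN$ over $\operatorname{Spf}\Oo_{\breve F}$ (\cite{Kr,RZ}) classifies tuples $(X,\iota,\lambda,\rho,\cF)$ in which
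\begin{enumerate}
\item $X$ is a strict formal $\Oo_{F_0}$-module with an $\Oo_F$-action $\iota$ and a principal polarization $\lambda$;
\item $\rho$ is an $\Oo_F$-linear quasi-isogeny from $X$ to $\bX$ modulo $\pi$ that preserves the polarizations;
\item $\cF\subset\Lie X$ is a local direct summand of rank $n-1$, and $\Oo_F$ acts by the structure map on $\cF$ and by its conjugate on $\Lie X/\cF$.
\end{enumerate}
The space $\bV=\Hom_{\Oo_F}(\bY,\bX)\otimes\mathbb Q$ is Hermitian of dimension $n$, with $h(x,y)=\lambda_\bY^{-1}y^\vee\lambda_\bX x$. For a subset $L\subset\bV$, let $\cZ(L)\subset\cN$ be the locus where all elements of $L$ lift to homomorphisms $\cY\to X$.

At a point of characteristic zero, the \emph{Tate lattice} $\Hom_{\Oo_F}(T\cY,TX)$ is unimodular of rank $n$ and sign $-\chi(\bV)$. Let $M$ be any lattice with these properties. It is determined by its norm $\fn(M)=(\pi_0^j)$, and $j$ belongs to
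\[
J_n=\{0\}\quad(n\text{ odd}),\qquad J_n=\{0,1,\dots,\lfloor d/2\rfloor\}\quad (n\text{ even}).
\]
Let $\cN_M\subset\cN$ be the closure of the part of the generic fiber where the Tate lattice is isometric to $M$. We check in Section \ref{sec:fiber} that $\cN$ is the union of the $\cN_M$, and that $\cZ(x)$ is a Cartier divisor for $x\ne0$. In particular $\cN_M=\cN$ if $p$ or $n$ is odd. For a lattice $L\subset\bV$ with basis $x_1,\dots,x_n$, put
\[
\Int_M(L)=\chi\bigl(\cN,\Oo_{\cN_M}\dt\Oo_{\cZ(x_1)}\dt\cdots\dt\Oo_{\cZ(x_n)}\bigr).
\]
This does not depend on the basis (Proposition \ref{prop:class}). We define $\Int(L)$ in the same way, with $\cN$ in place of $\cN_M$.

Our first result computes these numbers. Let $\Herm_t^{(j)}$ be the group of Hermitian $t\times t$ matrices over $\Oo_F$ whose diagonal entries lie in $(\pi_0^j)$, with its Haar probability measure. Write an integral lattice of rank $n$ and type $t$ as $L=L_0\perp L_1$, where $L_0$ is unimodular and $L_1$ has rank $t$ and Gram matrix $T\equiv0\bmod\pi$. If $j\in J_n$ and $\fn(L)\subset(\pi_0^j)$, put
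\[
m_j(L)=\begin{cases}
d\,(1-(-1)^n)/2&\text{if }t=0,\\[2pt]
\prod_{1\le i<t/2}(1-q^{2i})&\text{if $t$ is odd},\\[2pt]
\bigl(1-\chi(L_1)\,\mathfrak g_j(T)\bigr)\prod_{1\le i<t/2}(1-q^{2i})&\text{if $t>0$ is even},
\end{cases}
\]
where $\mathfrak g_j$ is the finite character sum
\[
\mathfrak g_j(T)=q^{t(d-2j)/2}\int_{\Herm_t^{(j)}}\chi(\det(1-TC))\,dC .
\]
In all other cases put $m_j(L)=0$.

\begin{theorem}\label{thm1}
Let $\fn(M)=(\pi_0^j)$. For every lattice $L\subset\bV$ of rank $n$,
\[
\Int_M(L)=\sum_{L\subset L'\subset L'^\sharp}\bigl(m_j(L')-m_{j+1}(L')\bigr),
\qquad
\Int(L)=\sum_{L\subset L'\subset L'^\sharp}m_0(L').
\]
\end{theorem}

For odd $p$ we have $\mathfrak g_0=q^{t/2}$, and we recover the formula of \cite{HLSY}.

The proof rests on a result about curves. Fix a character $\psi$ of $F_0$ with conductor $\Oo_{F_0}$. On every Hermitian space we take Fourier transforms with respect to $\psi(\tr_{F/F_0}(h(x,y)/\delta))$ and the self-dual measure, so that $\widehat{1_L}=\vol(L)1_{L^\sharp}$. Each unimodular lattice $\Lambda_0\subset\bV$ of rank $n$ gives an exceptional divisor $\Exc_{\Lambda_0}=\cZ(\Lambda_0)$, which is a projective space over $\Oo_{\breve F}/(\pi^d)$.

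\begin{theorem}\label{thm2}
Let $C$ be a smooth connected projective curve over $\kb$ with a morphism to $\cN$. Then $\phi_C(x)=\cZ(x)\cdot C$ extends to a Schwartz function on $\bV$, and
\[
\phi_C+\widehat{\phi_C}=\sum_{\Lambda_0}(\Exc_{\Lambda_0}\cdot\, C)\,1_{\Lambda_0}.
\]
\end{theorem}

We turn to local densities. For a lattice $\Lambda$, push the Haar probability measure of $\Lambda^n$ forward by the Gram matrix map $x\mapsto T(x)$. Let $\alpha(\Lambda,L)$ be the density of the result at a Gram matrix of $L$, where $\Herm_n(\Oo_F)$ has volume $1$. Let $\cH$ have Gram matrix $\delta^{-1}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. There is a polynomial $\alpha(M,L,X)$ with $\alpha(M,L,q^{-k})=\alpha(M\perp\cH^k,L)$, and we put
\[
\alpha'(M,L)=-\frac{\partial}{\partial X}\alpha(M,L,X)\Big|_{X=1}.
\]
Let $\cR$ be the finite set of isometry classes of lattices $\Lambda\subset\bV$ of rank $n$ with $\Lambda^\sharp\subsetneq\Lambda$ and $\fn(\Lambda)\subset\Oo_{F_0}$.

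\begin{theorem}\label{thm3}
For every lattice $L\subset\bV$ of rank $n$,
\[
\Int_M(L)=\frac{\alpha'(M,L)}{\alpha(M,M)}+\sum_{\Lambda\in\cR}c_\Lambda\frac{\alpha(\Lambda,L)}{\alpha(\Lambda,\Lambda)},
\]
where the $c_\Lambda$ are the unique rational numbers for which the right side vanishes at all $L\in\cR$.
\end{theorem}

\begin{remark}
For odd $p$, the members of $\cR$ are the sums of a unimodular lattice and $\cH^i$ with $i\ge1$. Theorem \ref{thm3} is then the conjecture of \cite{HSY2}, and its case $n=2$ is the formula of \cite{HSY1}. Those papers use the variable $X^2$, which accounts for their factor $2$.
\end{remark}

We follow \cite{LZ1} in fixing a sublattice of corank one, separating horizontal from vertical components, and taking Fourier transforms. Theorem \ref{thm2} is an analogue of the local modularity proved there. The partial Fourier transform comes from \cite{LZ2,HLSY}. In \cite{HLSY} a translation invariance of $\phi_C$ is enough, and the horizontal part is reduced to the case $n=2$. Here we use the exact Fourier transform, and we compare lattices of different ranks. We treat the horizontal part by Weierstrass preparation, without quasi-canonical liftings. On the analytic side we first replace $\cH$ by the unimodular plane $\cU$ with Gram matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and return to $\cH$ by a duality.

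Section \ref{sec:prelim} collects facts on lattices and deformations. Section \ref{sec:fiber} describes the special fiber and proves Theorem \ref{thm2}. Section \ref{sec:decomp} decomposes the cycles of corank one. In Section \ref{sec:int} we derive three relations that determine the intersection numbers. Section \ref{sec:den} verifies the same relations for local densities and proves Theorems \ref{thm1} and \ref{thm3}.

Throughout, $\val$ is the normalized valuation of $F_0$, and $\Lf\subset\bV$ is a nondegenerate lattice of rank $n-1$. Its orthogonal complement is $\bW$, the orthogonal projection to $\bW$ is $\pr$, and $\bW_r=\{x\in\bW:\val Q(x)\ge r\}$. Thus $\bW_r^\sharp=\bW_{-r}$ and $\vol\bW_r=q^{-r}$. The Hermitian line not isometric to $\bW$ is denoted by $W$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hermitian lattices}
We use the following facts from \cite[V, \S3]{Se}. One has $\tr(\pi^i\Oo_F)=(\pi_0^{\lfloor(i+d)/2\rfloor})$ and $\Nm(1+\pi^d\Oo_F)=1+\pi_0^d\Oo_{F_0}$, and $\chi$ has conductor $\pi_0^d$. If $c<d$ and a unit $u$ satisfies $\Nm u\equiv1\bmod\pi_0^c$, then $u\equiv1\bmod\pi^c$.

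\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item If $0\le c\le d$ and $u$ is a unit with $\Nm u\equiv1\bmod\pi_0^c$, then $u$ is congruent modulo $\pi^c$ to an element of norm $1$.
\item $\Oo_{F_0}=\Nm(\Oo_F)+\tr(\Oo_F)$.
\item A unimodular lattice of rank $n$ is determined by its sign and its norm. The norm is $(\pi_0^j)$ with $j\in J_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate from the facts above. For (2), note that $\pi_0$ is a norm, every unit is a norm modulo $\pi_0^{d-1}$, and $d-1\ge\lfloor d/2\rfloor$. The first claim of (3) is due to Jacobowitz \cite[\S\S8, 10]{J}. The norm contains $\tr\Oo_F$. If it is a proper ideal, then $h$ is alternating modulo $\pi$, so $n$ is even.
\end{proof}

\subsection{Dieudonn\'e modules and deformations}
We use duality, displays and Grothendieck--Messing theory for strict $\Oo_{F_0}$-modules; see \cite{Fa,ACZ}, \cite[\S3]{KRZ} and the appendix of \cite{LMZ}. Our groups and their duals are formal, and we need only square-zero thickenings, so $p=2$ is allowed.

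Consider a point of $\cN$ over an algebraically closed field $\Omega$. A generator of the Dieudonn\'e module of $\bY$ identifies the isocrystal of $X$ with $\bV\otimes_{\Oo_{F_0}}W_{\Oo_{F_0}}(\Omega)$. Let $\tau$ be the Frobenius of the second factor. The Dieudonn\'e module of $X$ is a unimodular lattice $\sM$, and $\Lie X=\sM/\pi\tau^{-1}\sM$. A hyperplane $\cF$ exists exactly when $\pi$ has rank at most one on $\Lie X$, that is, when
\begin{equation}\label{eq:length}
\operatorname{length}\bigl((\sM+\tau\sM)/\sM\bigr)\le1 .
\end{equation}
It is unique if the length is $1$ and arbitrary if the length is $0$. Every unimodular lattice satisfying \eqref{eq:length} occurs.

Over a general base $S$, let $D$ be the value of the crystal of $X$, so that $\Lie X=D/\Fil$. It is locally free over $\Oo_F\otimes_{\Oo_{F_0}}\Oo_S$, and $\lambda$ induces a perfect skew-symmetric pairing $\langle\,,\rangle$ on it. This pairing is alternating, also over thickenings. Indeed, write the display at a closed point in a symplectic basis adapted to $\Fil$. As in \cite{NO}, multiply its matrix by $\left(\begin{smallmatrix}1&([t_{ij}])\\0&1\end{smallmatrix}\right)$ with $t_{ij}=t_{ji}$. This polarized deformation realizes every tangent vector exactly once. So the deformation ring of $(X,\lambda)$ is a power series ring over $\Oo_{\breve F_0}$, in which $2$ is not a zero divisor.

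Put $\epsilon=\pi\otimes1-1\otimes\pi$ and $\bar\epsilon=\epsilon+1\otimes\delta$. Then $\ker\epsilon=\bar\epsilon D$, $\ker\bar\epsilon=\epsilon D$ and $\langle\epsilon u,v\rangle=-\langle u,\bar\epsilon v\rangle$. Let $\cG\subset D$ be the preimage of $\cF$. The Kr\"amer condition says that
\begin{equation}\label{eq:flag}
\bar\epsilon D\subset\cG,\qquad \epsilon\cG\subset\Fil\subset(\epsilon\cG)^\perp,\qquad \Fil\subset\cG .
\end{equation}
Conversely, these inclusions force $\Fil$ to be Lagrangian and $\Oo_F$-stable. The first two conditions define a $\bP^1$-bundle over $\bP^{n-1}$, because $\epsilon\cG$ is an isotropic summand of rank $n-1$. Since $\epsilon\cG\subset\cG$, the third is a single equation: the vanishing of $\Fil/\epsilon\cG\to D/\cG$.

We fix a generator $e$ of the crystal of $\cY$. The Hodge filtration of $\cY$ is spanned by $\epsilon e$.

\begin{lemma}\label{lem:local}
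Let $R$ be the completed local ring of $\cN$ at a closed point.
\begin{enumerate}
\item $R\cong\Oo_{\breve F}[[t_1,\dots,t_n]]/(f)$ for some $f$. If $(\epsilon\cG)^\perp\not\subset\cG$ at the point, then $R$ is formally smooth of relative dimension $n-1$.
\item $\operatorname{Spec}R[1/\pi]$ is regular of dimension $n-1$ at each closed point. Inside it, $\cZ(x)$ has smaller dimension for $x\neq0$, and $\cZ(\Lf)$ is finite and reduced.
\end{enumerate}
\end{lemma}
\begin{proof}
Lifts across a square-zero thickening correspond to lifts of the solution of \eqref{eq:flag}. If the equation has nonzero differential on the special fiber, then $R$ is formally smooth of relative dimension $n-1$. This happens when $(\epsilon\cG)^\perp\not\subset\cG$. Otherwise the tangent space has dimension $n$. Consider a surjection of Artin rings whose kernel $I$ is killed by the maximal ideal. The value of the equation at any lift to the $\bP^1$-bundle is a well-defined functorial obstruction in $I$. So the obstruction space is one-dimensional, and $R$ has at most one relation.

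A closed point of $R[1/\pi]$ comes from an $\Oo_K$-point, with $K/\breve F$ finite. Deform it over $\Oo_K[t]/(t^2)$ and invert $\pi$. Its tangent space is then that of the scheme \eqref{eq:flag} over $K$. There $\Fil=\epsilon\cG\oplus\cG^\perp$, so this scheme is $\bP^{n-1}_K$. Together with (1), this gives regularity. The cycle $\cZ(x)$ imposes the linear condition $x(e)\in\cG$. Independent vectors impose independent conditions, since $D\otimes K$ is a base change of the isocrystal. This proves the last two claims.
\end{proof}

\subsection{Special divisors and exceptional divisors}
Following the method of \cite{Ho}, we use the line bundles
\[
\cK=(\epsilon\cG)^\perp/\Fil\ \subset\Lie X,\qquad \cK'=\Lie X/\cF
\]
and the map $\theta:\cK'\to\cK$ induced by $\epsilon$. We have $\bar\epsilon\cK=0$, since $\bar\epsilon(\epsilon\cG)^\perp\subset\cG^\perp\subset\Fil$. Let $\tZ(x)\subset\cZ(x)$ be the locus where $x(\Lie\cY)\subset\cF$.

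\begin{lemma}\label{lem:div}
\begin{enumerate}
\item Near a point of $\cZ(x)$, the ideal of $\tZ(x)$ is generated by one element $a$, and the ideal $I$ of $\cZ(x)$ by $\theta a$. The sheaf $I/I^2$ is a quotient of $\cK^{-1}|_{\cZ(x)}$.
\item The zero locus of $\theta$ is the disjoint union of the $\Exc_{\Lambda_0}$. Each is a $\bP^{n-1}$ over $\Oo_{\breve F}/(\delta)$, on which $\cK'\cong\Oo(1)$ and $\cK\cong\Oo(-1)$.
\item If $L$ has rank $n$, then $\cZ(L)$ is a projective scheme over some $\Oo_{\breve F}/(\pi^N)$. It is empty unless $L$ is integral.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Modulo $I^2$, the homomorphism $x$ induces a map of crystals. The obstruction to lifting $x$ is the image of $\epsilon x(e)$ in $\Lie X$. This equals $\theta(a)\in\cK$, where $a$ is the image of $x(e)$ in $\cK'$. Now apply Nakayama's lemma.

(2) At a closed point where $\theta=0$, the lattice $\sM$ is $\tau$-stable. So the point lies on $\cZ(\Lambda_0)$ for a unique $\Lambda_0$, and by (1) the zero locus of $\theta$ is locally contained in $\cZ(\Lambda_0)$. Over $\cZ(\Lambda_0)$ we have $X=\cY\otimes\Lambda_0$, hence $\theta=0$. Any hyperplane $\cF$ then satisfies the Kr\"amer condition exactly when $\delta=0$. Here $\Fil=\epsilon D$, so the symplectic plane $(\epsilon\cG)^\perp/\epsilon\cG$ is an extension of $\cK$ by $\epsilon D/\epsilon\cG\cong\cK'$.

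(3) Integrality follows from the definition of $h$. Over $\cZ(L)$, the group $X$ is a quotient of $\cY\otimes L$ by a subgroup of fixed order. So $\cZ(L)$ is closed in the $\pi$-adic completion of a projective scheme. It has no point of characteristic zero, because $\cY\otimes L$ has signature $(n,0)$.
\end{proof}

Let $\bar\cY$ denote $\cY$ with the conjugate action of $\Oo_F$.

\begin{lemma}\label{lem:sign}
Every Tate lattice has sign $-\chi(\bV)$.
\end{lemma}
\begin{proof}
If $n=1$, then $X=\bar\cY$, with polarization $a\lambda_\cY$ for some $a\in F_0^\times$. Both Hermitian lines consist of the conjugate-linear elements $u$ of a quaternion algebra containing $F$, with $Q(u)=-au^2$. The algebra $\End(\bY)\otimes\mathbb Q$ is a division algebra, while $\End_{\Oo_{F_0}}(T\cY)\otimes\mathbb Q$ is split. So the signs differ. Call these lines $\bV_1$ and $V_1$.

In general let $V$ be the span of the Tate lattice. The Galois representation $\Hom_F(V_1,\det V)$ is crystalline with all Hodge--Tate weights zero. It is trivial, since the residue field is algebraically closed. The crystalline comparison therefore identifies it with $\Hom_F(\bV_1,\det\bV)$ as a Hermitian line.
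\end{proof}

\section{The special fiber}\label{sec:fiber}

\subsection{Vertex lattices}
A lattice $\Lambda\subset\bV$ of rank $n$ is a vertex lattice if $\pi\Lambda^\sharp\subset\Lambda\subset\Lambda^\sharp$. In that case $Q(\Lambda^\sharp)\subset F_0\cap\pi^{-1}\Oo_F=\Oo_{F_0}$. Hence $\pi h$ induces a symplectic form $(\,,)$ on the $\mathbb F_q$-space $\bar V=\Lambda^\sharp/\Lambda$, whose dimension we call $2m$. Also, for every $\Lf$,
\begin{equation}\label{eq:pr}
\pr\Lambda=(\Lambda^\sharp\cap\bW)^\sharp\supset\bW_0 .
\end{equation}
For odd $p$ the next two lemmas are part of the Bruhat--Tits stratification of \cite{RTW,HLSY}.

\begin{lemma}\label{lem:vertex}
For a geometric point $z$ of $\cN$, the set $\Lambda_z=\{x:z\in\cZ(x)\}=\sM\cap\bV$ is a vertex lattice.
\end{lemma}
\begin{proof}
Put $\sM_i=\sM+\tau\sM+\dots+\tau^i\sM$, and let $r$ be minimal with $\sM_r$ stable under $\tau$. Then $\sM_r$ is spanned by $\Lambda_z^\sharp$, and $\bigcap_l\tau^l\sM$ by $\Lambda_z$. We may assume $r>0$. By \eqref{eq:length}, both $\sM_{i-1}$ and $\tau\sM_{i-1}$ have colength one in $\sM_i$ for $1\le i\le r$. Hence $\sM_i\cap\tau\sM_i=\tau\sM_{i-1}$ for $1\le i<r$. It follows that
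\[
\pi\sM_r\subset\bigcap_{l\in\mathbb Z}\tau^l\sM_{r-1}=\dots=\bigcap_{l\in\mathbb Z}\tau^l\sM .\qedhere
\]
\end{proof}

Let $\Lambda$ be a vertex lattice. Let $Y_\Lambda$ be the variety over $\kb$ of Lagrangians $U$ in $\bar V$ with $\dim(U+U^{(q)})\le m+1$. Over $\cZ(\Lambda)_{\rm red}$, the rule $x\mapsto\Lie(\pi x)$ defines a map $s:\bar V\otimes\Oo\to\Lie X$. At each point its kernel is the image of $\tau^{-1}\sM$. Thus $U=\ker s$ is a Lagrangian subbundle, and $U^{(q)}$ is the image of $\sM$.

\begin{lemma}\label{lem:DL}
\begin{enumerate}
\item The morphism $\cZ(\Lambda)_{\rm red}\to Y_\Lambda$ given by $U$ is proper and surjective, with connected fibers.
\item Every connected component of $Y_\Lambda$ contains an $\mathbb F_q$-rational Lagrangian.
\item For $x\in\Lambda^\sharp$, the scheme $\cZ(x)\cap\cZ(\Lambda)_{\rm red}$ is defined by the condition $x\in U$.
\end{enumerate}
\end{lemma}
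\begin{proof}
Part (1) follows from the description of points around \eqref{eq:length} and Lemma \ref{lem:div}(3).

For (2), cover the Lagrangian Grassmannian by rational charts of symmetric matrices $A$. In a chart, $Y_\Lambda$ is given by $\operatorname{rank}(A-A^{(q)})\le1$. It is a finite \'etale cover of the cone of symmetric matrices of rank at most one. So each component contains a point over $0$.

For (3), note that $x$ lifts exactly when $g=\pi x$ kills $\bY[\pi]$. Choose a coordinate $t$ on $\bY$. Then $\bY[\pi]$ is defined by $t^q=0$. If $\Lie g=0$, the lowest term of $g$ has degree $i>1$. Since $g$ commutes with $\mu_{q-1}\subset\Oo_{F_0}$, which acts strictly, we have $i\equiv1\bmod q-1$, so $i\ge q$. Hence $g$ kills $\bY[\pi]$ if and only if $\Lie g=0$.
\end{proof}

\subsection{The components $\cN_M$}

\begin{lemma}\label{lem:flat}
$\cN$ is flat over $\Oo_{\breve F}$.
\end{lemma}
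\begin{proof}
Let $\mathcal B$ be the set of closed points where $\pi$ divides the equation $f$ of Lemma \ref{lem:local}. The special fiber is regular of dimension $n$ at these points, and has dimension $n-1$ at the others. An irreducible component of a $\kb$-algebra formally of finite type has the same dimension at all its closed points. So $\mathcal B$ is open and closed.

Suppose that $\mathcal B$ is not empty. By Lemmas \ref{lem:vertex} and \ref{lem:DL}, it contains some $\Exc_{\Lambda_0}$. Choose such a $\Lambda_0$ with $\fn(\Lambda_0)$ maximal, and choose $v\in\Lambda_0$ with $Q(v)$ generating $\fn(\Lambda_0)$.

If $Q(v)$ is not a unit, then $\Lambda=\{x\in\Lambda_0:h(x,v)\in\pi\Oo_F\}$ is a vertex lattice with $Y_\Lambda=\bP^1$. So $\cZ(\Lambda)$ is connected and lies in $\mathcal B$. It contains the exceptional divisor of the unimodular lattice $\Lambda+\Oo_F\pi^{-1}v$, whose norm is larger. Hence $Q(v)$ is a unit.

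At the point of $\Exc_{\Lambda_0}$ with $\cG=(\pi v(e))^\perp$, the vector $v(e)$ lies in $(\epsilon\cG)^\perp$ but not in $\cG$. By Lemma \ref{lem:local}(1) this point is not in $\mathcal B$, a contradiction.
\end{proof}

Lemmas \ref{lem:local} and \ref{lem:div} now show that $\cN$ is reduced of pure dimension $n$. For $x\ne0$ they give an identity of Cartier divisors and an isomorphism
\begin{equation}\label{eq:tilde}
\cZ(x)=\tZ(x)+\sum_{\Lambda_0\ni x}\Exc_{\Lambda_0},\qquad \Oo(\cZ(x))|_{\cZ(x)}\cong\cK|_{\cZ(x)} .
\end{equation}
On an affine open $\operatorname{Spf}A\subset\cN$, the Tate lattices form a local system on $\operatorname{Spec}A[1/\pi]$, so their isometry class is locally constant. The closures of the resulting pieces glue to the $\cN_M$. By Lemma \ref{lem:sign}, each component of a completed local ring of $\cN$ lies in exactly one $\cN_M$. The completed local rings of $\cN_M$ are defined by factors of $f$, so they are Cohen--Macaulay.

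\subsection{Proof of Theorem \ref{thm2}}
Let $\Lambda=\Lambda_z$, where $z$ is a geometric generic point of $C$. Then $C$ maps to $\cZ(\Lambda)$. The function $\phi=\phi_C$ vanishes outside $\Lambda^\sharp$, and by \eqref{eq:tilde} it equals $\deg\cK$ on $\Lambda$. If $m=0$, the theorem says that $\Exc_\Lambda\cdot\, C=2\deg\cK$, which follows from Lemma \ref{lem:div}(2).

Assume $m>0$. By Lemma \ref{lem:DL}(3), $\phi$ is a function on $\bar V$. For $x\ne0$ in $\bar V$, its value is the degree of the divisor $\{x\in U\}$ on $C$. Generically $\cK=\pi\Lie X=s(U^{(q)})$. So $\cK=U^+/U$ for a subbundle $U^+\supset U+U^{(q)}$ of rank $m+1$. Put $U^-=(U^+)^\perp$, so that $\deg U^-=\deg U^+$. Define
\[
\phi'(0)=\deg(U^{(q)}/U^-),\qquad\phi'(y)=\deg\{y\in U^-\}\quad(0\ne y\in\bar V).
\]

\emph{Step 1: $\widehat\phi=-\phi'$.} Let $\cE$ and $\cE'$ be bundles of the same rank $r$ on $C$. On the bundle $\bP(\cE)$ of lines in $\cE$,
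\begin{equation}\label{eq:chern}
\deg c_r(\cE'\otimes\Oo(q))=q^{r-1}(\deg\cE'-q\deg\cE).
\end{equation}
First take $\cE=U\oplus\Oo$ and $\cE'=U^+$, with the section
\[
(u,t)\longmapsto t^{q-1}u-u^{(q)} .
\]
It has no zero with $t=0$. Its zero scheme is therefore the disjoint union of the loci $\{x\in U\}$ for $x\in\bar V$. The locus for $x=0$ is a copy of $C$ with excess bundle $U^+/U$. Hence
\[
N:=\sum_{x\in\bar V}\phi(x)=q^m(\deg U^+-q\deg U)=-q^m\phi'(0).
\]
Next fix $y\ne0$. Take $\cE=U$, and let $\cE'$ be the kernel of $(\,\cdot\,,y)$ on $U^+$. It has rank $m$ and degree $\deg U^++\phi'(y)$. The same expression with $t=(u,y)$ is a section of $\cE'\otimes\Oo(q)$. Its zero scheme is the disjoint union of the divisors $\{x\in U\}$ with $(x,y)=1$. By \eqref{eq:chern},
\[
N_1:=\sum_{(x,y)=1}\phi(x)=q^{-1}N+q^{m-1}\phi'(y).
\]
Now $\vol\Lambda=q^{-m}$, and $\phi$ is invariant under $\mathbb F_q^\times$. So $\widehat\phi(0)=q^{-m}N=-\phi'(0)$ and $\widehat\phi(y)=q^{-m}(N-qN_1)=-\phi'(y)$.

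\emph{Step 2: the difference $\phi-\phi'$.} The map $U^{(q)}/U^-\to U^+/U$ vanishes on the scheme where $U=U^{(q)}$. The fixed scheme of Frobenius on the Grassmannian is \'etale. So this divisor is the disjoint union of the loci $\{U=\Lambda_0/\Lambda\}$, which are the pullbacks of the $\Exc_{\Lambda_0}$ by Lemma \ref{lem:DL}(3). This proves the theorem at $y=0$.

Let $y\neq0$, and suppose that $y\in U$ holds to order exactly $v>0$ at a point of $C$. Then $y\in U^{(q)}$ holds to order $qv>v$. Factoring the image of $y$ in $U^+/U$ through $U^{(q)}/U^-$, we see that $v$ is the sum of the multiplicities of $\{y\in U^-\}$ and $\{U=U^{(q)}\}$ at that point. Summing over these points gives $\phi(y)-\phi'(y)=\sum_{\Lambda_0\ni y}\Exc_{\Lambda_0}\cdot\, C$. \qed

\section{Decomposition of special cycles}\label{sec:decomp}

\subsection{Cycles of corank one}

\begin{lemma}\label{lem:corank}
The cycle $\cZ(\Lf)$ is the $\pi$-adic completion of a projective $\Oo_{\breve F}$-scheme with finite reduced generic fiber. The Tate lattice identifies the geometric points of that fiber with the unimodular lattices in $\Lf_F\perp W$ that contain $\Lf$.
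\end{lemma}
\begin{proof}
Let $z\in\cZ(\Lf)$. A vector $y+x\in\Lambda_z^\sharp$, with $y\in\Lf_F$ and $x\in\bW$, satisfies $y\in(\Lf)^\sharp$ and $Q(y+x)\in\Oo_{F_0}$. So it lies in a bounded set independent of $z$. Hence all the $\Lambda_z$ contain one lattice of rank $n$, and $\cZ(\Lf)_{\rm red}$ is projective.

If $\cZ(\Lf)$ were not $\pi$-adic, it would have a $\kb[[t]]$-point not factoring through $\cN_{\rm red}$. Over $\kb((t))$, the group $X$ is isogenous to the product of $\bY^{n-1}$ and a one-dimensional group of $\Oo_F$-height one. So it is isoclinic. An isoclinic $p$-divisible group over $\kb[[t]]$ is isogenous to a constant one \cite[\S\S2--3]{OZ}. The point therefore lies on $\cZ(L)$ for some $L$ of rank $n$. This is a scheme, which is a contradiction.

In characteristic zero, $X$ is isogenous to an orthogonal product $(\cY\otimes\Lf)\times\bar\cY$. The framing of the last factor is unique up to $F^\times$, and all elements of $F^\times$ lift. So all such $X$ are quasi-isogenous compatibly with the framings. By Tate's theorem \cite{T} and Lemma \ref{lem:sign}, they correspond to the stated lattices. The generic fiber is finite and reduced by Lemma \ref{lem:local}(2). Finally, an ample line bundle on $\cZ(\Lf)\otimes\Oo_{\breve F}/(\pi^N)$, for large $N$, extends over the finite horizontal part. So $\cZ(\Lf)$ is algebraizable.
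\end{proof}

For a lattice $L\subset\bV$ with basis $x_1,\dots,x_r$, where $r\in\{n-1,n\}$, put
\[
\xi(L)=[\Oo_{\cN_M}\dt\Oo_{\cZ(x_1)}\dt\cdots\dt\Oo_{\cZ(x_r)}]
\]
in the Grothendieck group of coherent sheaves on $Z=\cZ(L)\cap\cN_M$. For odd $p$, independence of the basis is due to Howard \cite{Ho}.

\begin{proposition}\label{prop:class}
The class $\xi(L)$ does not depend on the basis. It is a combination of classes of integral subschemes of dimension at most $n-r$. For $r=n-1$, each horizontal component of $Z$ has coefficient $1$. Moreover $\Int=\sum_M\Int_M$.
\end{proposition}
\begin{proof}
Let $I$ be the ideal of $Z$ in $\cN_M$. The obstructions of Lemma \ref{lem:div}(1) are $\Oo_F$-linear in $x$. They embed the normal cone $\operatorname{Spec}\bigoplus I^i/I^{i+1}$ in the rank $r$ vector bundle $\Hom_{\Oo_F}(L,\cK)$ over the projective scheme $Z$. The $I$-adic filtration of the Koszul complex shows that $\xi(L)$ is the derived restriction of the structure sheaf of this cone to the zero section. This description involves no basis.

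The cone has dimension $n$, and the zero section is cut out by $r$ successive Cartier divisors. This gives the bound on dimensions. The horizontal coefficients are $1$ by Lemma \ref{lem:local}(2). For $r=n$, the same argument gives the zero class if $\Oo_{\cN_M}$ is replaced by a sheaf with support of dimension less than $n$. Applying this to the cokernel of $\Oo_\cN\to\bigoplus_M\Oo_{\cN_M}$ proves the last claim.
\end{proof}

\subsection{The horizontal components}
Let $X$ be a point of $\cZ(\Lf)$ over $\Oo_K$ whose Tate lattice meets $\Lf_F$ exactly in $\Lf$. Thus $\Hom_{\Oo_F}(\cY,X)=\Lf$. For $x\notin\Lf_F$, let $v_X(x)$ be the valuation at $X$ of an equation of $\cZ(x)$, normalized by $\ord\pi=1$.

\begin{proposition}\label{prop:hor}
The function $\Theta(x)=\sum_{y\in\Lf_F/\Lf}v_X(y+x)$ satisfies $\Theta(\pi x)=\Theta(x)+1$ for all nonzero $x\in\bW_0$.
\end{proposition}

The proof places the obstructions in a one-dimensional formal group. This is modeled on Artin's use of the formal Brauer group in \cite{Ar}.

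\begin{proof}
Let $A$ be an Artin local $\Oo_K$-algebra with residue field $\kb$. Let $G_X(A)$ be the set of classes of $\Oo_F$-linear extensions of strict $\Oo_{F_0}$-modules
\[
0\to X_A\to\cE\to\cY_A\to0\qquad\text{with}\qquad\epsilon\Lie\cE\subset\cK,
\]
together with an $\Oo_F$-linear splitting over $\kb$. It is a group under Baer sum. The functor $G_X$ is closed in the deformation space of $X_{\kb}\times\bY$.

Over a square-zero thickening, lift $e$ to an element $\tilde e$ of the crystal of $\cE$. The filtrations compatible with the exact sequence are spanned by $\Fil$ and $\epsilon\tilde e+u$, where $u$ is well defined in $\Lie X$. The condition on $\Lie\cE$ says that $u\in\cK$. This implies $\Oo_F$-stability, because $\bar\epsilon\cK=0$. Hence $G_X$ is a smooth one-dimensional formal group. We fix a coordinate on it.

Let $z$ be the reduction of $X$. For $x\in\Lambda_z$, let $o(x)\in G_X(\Oo_K)$ be the product extension, with its splitting over $\kb$ changed by $x$. The map $o$ is additive, and $o(x)$ vanishes over a quotient of $\Oo_K$ exactly when $x$ lifts to it. So $\ker o=\Lf$ and $\ord o(x)=v_X(x)$. All of this also applies to $\bar\cY$, for which $\cK=\Lie\bar\cY$.

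Choose an $\Oo_F$-linear $g:X\to\bar\cY$ that is surjective on Tate modules. It kills $\Lf$. Push-out gives a homomorphism $g_*:G_X\to G_{\bar\cY}$ with $g_*o(x)=o(gx)$. We claim that, on points over any finite extension of $\Oo_K$,
\[
\ker g_*=o(\Lambda_z\cap\Lf_F).
\]
Indeed, if $g_*\cE=0$, then $g$ extends to $\cE$. The kernel $T'$ of $T\cE\to T\bar\cY$ is an extension of $T\cY$ by $T\cY\otimes\Lf$. So $\Hom_{\Oo_F}(T\cY,T')$ is crystalline with all weights zero, hence trivial. By Tate's theorem $\cE$ splits, so $\cE=o(x)$ for some $x\in\Lambda_z$. Then $gx$ lifts to characteristic zero, which forces $gx=0$. This proves the claim.

The roots of the power series $g_*$ are simple, since it is a nonzero homomorphism in characteristic zero. Weierstrass preparation gives a constant $c$ such that, for $x\in\Lambda_z\setminus\Lf_F$,
\[
\ord o(gx)=c+\sum_{y\in(\Lambda_z\cap\Lf_F)/\Lf}\ord o(x-y)=c+\Theta(\pr x).
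\]
By Gross \cite{G}, the endomorphism ring of $\cY$ modulo $\pi^i$ is $\Oo_F+\pi^{i-1}\End(\bY)$. The quotient $\End(\bY)/\Oo_F$ is free of rank one over $\Oo_F$. So replacing $x$ by $\pi x$ raises the left side by $1$. We conclude by \eqref{eq:pr}.
\end{proof}

\section{Intersection numbers of special divisors}\label{sec:int}

\subsection{Three relations}
Define a function $P_M$ on lattices of rank $n$ in $\bV$, supported on integral lattices, by
\[
\Int_M(L)=\sum_{L\subset L'}P_M(L').
\]
It depends only on the isometry class, because the unitary group of $\bV$ acts on $\cN_M$.

Let $P$ be any function of the isometry class that vanishes unless $\fn(L)\subset\Oo_{F_0}$. Given $\Lf$, define the finite sums
\[
\Sigma_r=\sum_{\substack{L\cap\Lf_F=\Lf\\ \pr L=\bW_r}}P(L),\qquad
\Sigma'_r=\sum_{\substack{L\cap\Lf_F=\Lf\\ L\cap\bW=\bW_r}}P(L).
\]
Let $\nu_M(\Lf)$ be the number of lattices in $\Lf_F\perp W$ that are isometric to $M$ and meet $\Lf_F$ in $\Lf$.

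\begin{proposition}\label{prop:AB}
The function $P=P_M$ satisfies the following for every $\Lf$.
\begin{itemize}
\item[(A)] $\Sigma_r=\nu_M(\Lf)$ for all $r\ge1$.
\item[(B)] If $\Lf$ is integral of type at least $2$, then $\Sigma'_r+q^r\vol(\Lf)\Sigma_{-r}=0$ for all $r$.
\end{itemize}
\end{proposition}
\begin{proof}
As in \cite{HSY2}, define difference classes by $\xi(\Lf)=\sum_{\Lf\subset\Lf_1\subset\Lf_F}\xi^\circ(\Lf_1)$. For $x\notin\Lf_F$, put $f(x)=\chi(\xi^\circ(\Lf)\dt\Oo_{\cZ(x)})$. M\"obius inversion and Proposition \ref{prop:class} give
\begin{equation}\label{eq:f}
f(x)=\sum_{\substack{L\cap\Lf_F=\Lf\\x\in L}}P_M(L)=\sum_Xv_X(x)+\sum_Cn_C\phi_C(x).
\end{equation}
Here $X$ runs over the $\nu_M(\Lf)$ points of $\cN_M$ to which Proposition \ref{prop:hor} applies. The $C$ are finitely many curves mapping to $\cZ(\Lf)$, and $n_C\in\mathbb Z$. For $0\ne x\in\bW$,
\begin{equation}\label{eq:partial}
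\sum_{y\in\Lf_F/\Lf}f(y+x)=\sum_r\Sigma_r1_{\bW_r}(x).
\end{equation}
Each $\phi_C$ is invariant under a vertex lattice containing $\Lf$. By \eqref{eq:pr}, its contribution to \eqref{eq:partial} is constant on $\bW_0$. So (A) follows from Proposition \ref{prop:hor}.

A primitive sublattice of corank one in a unimodular lattice has type at most $1$. So under the hypothesis of (B) there is no horizontal term. By \eqref{eq:tilde}, the intersection number of $\xi(\Lf)$ with $\Exc_{\Lambda_0}$ is a constant depending only on $\Lambda_0$ if $\Lf\subset\Lambda_0$, and it is zero otherwise. Hence that of $\xi^\circ(\Lf)$ vanishes unless $\Lambda_0\cap\Lf_F=\Lf$, which is excluded. Theorem \ref{thm2} now shows that $f$ extends to a Schwartz function with $\widehat f=-f$. On $\bW\setminus\{0\}$, equations \eqref{eq:f} and \eqref{eq:partial} give
\[
f=\sum_r\Sigma'_r1_{\bW_r},\qquad\widehat f=\vol(\Lf)\sum_rq^{-r}\Sigma_r1_{\bW_{-r}} .
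\]
Comparing coefficients proves (B).
\end{proof}

The framing object $\bX\times(\bY\otimes\cU)$ gives a Kr\"amer model $\cN'$ with Hermitian space $\bV\perp\cU_F$.

\begin{proposition}\label{prop:C}
For unimodular $L$ we have $P_M(L)=d(1-(-1)^n)/2$. For every $L$,
\begin{itemize}
\item[(C)] $P_{M\perp\cU}(L\perp\cU)=P_M(L)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $x_1,\dots,x_n$ be a basis of $L$. We expand products by \eqref{eq:tilde}. A term containing an exceptional divisor is an intersection number of line bundles on that divisor. On it, $\cZ(x)$ restricts to $\Oo(-1)$ and $\tZ(x)$ to $\Oo(1)$, provided $x$ lies in the corresponding lattice.

If $L$ is unimodular, the $\tZ(x_i)$ have no common point. Hence
\[
\Int_M(L)=\sum_{i=1}^n\tZ(x_1)\cdots\tZ(x_{i-1})\cdot\Exc_L\cdot\,\cZ(x_{i+1})\cdots\cZ(x_n)=\mu\sum_{i=1}^n(-1)^{n-i},
\]
where $\mu$ is the multiplicity of $\Exc_L\cap\,\cN_M$. For odd $n$ we have $\cN_M=\cN$ and $\mu=d$.

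For (C), let $e_1,e_2$ be the standard basis of $\cU$. Over $\tZ(e_1)\cap\tZ(e_2)\subset\cN'$, the factor $\cY\otimes\cU$ splits off orthogonally and its Lie algebra lies in $\cF$. This identifies the intersection with $\cN$, compatibly with the $\cZ(x_i)$. It has codimension two. So the two equations form a regular sequence on the Cohen--Macaulay formal scheme $\cN'_{M\perp\cU}$. They cut out a Cohen--Macaulay closed subscheme of pure dimension $n$ in the reduced $\cN$, hence a union of components. By Lemma \ref{lem:norm}(3), $\cU$ can be cancelled among unimodular lattices of positive rank, so this union is $\cN_M$.

Let $E$ be the sum of the $\Exc_{\Lambda_0}$ with $\Lambda_0\supset L\perp\cU$. We obtain
\[
\Int_{M\perp\cU}(L\perp\cU)-\Int_M(L)=E\cdot\bigl(\tZ(e_1)+\cZ(e_2)\bigr)\cdot\cZ(x_1)\cdots\cZ(x_n)=0,
\]
because the middle factor is trivial on $E$. Every integral lattice containing $L\perp\cU$ has the form $L'\perp\cU$, so (C) follows.
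\end{proof}

\subsection{The relations determine the intersection numbers}

\begin{lemma}\label{lem:shell}
Let $L\subset\bV$ have rank $n$, and let $w\in L^\sharp$ be such that $Q(w)$ generates $\fn(L^\sharp)$. Suppose that
\[
L'\cap w^\perp=L\cap w^\perp,\qquad\vol L'=\vol L,\qquad\fn(L'^\sharp)\subset\fn(L^\sharp).
\]
Then $L'$ is isometric to $L$.
\end{lemma}
\begin{proof}
Put $\Lf=L\cap w^\perp$. The vector $w$ is primitive in $L^\sharp$. Both $L^\sharp$ and $L'^\sharp$ meet $Fw$ in $\Oo_Fw$ and project onto $(\Lf)^\sharp$. So there are linear maps $\ell,\ell':(\Lf)^\sharp\to F/\Oo_F$ with $L^\sharp=\{y+aw:a\in\ell(y)\}$, and likewise for $L'^\sharp$. The hypothesis on norms gives
\[
\Nm a\equiv\Nm a'\bmod\Oo_{F_0}\qquad(a\in\ell(y),\ a'\in\ell'(y)).
\]
Thus $\ell$ and $\ell'$ have the same kernel. They have the same image $\pi^{-c}\Oo_F/\Oo_F$, and $\ell'=u\ell$ for a unit $u$ with $\Nm u\equiv1\bmod\pi_0^c$. Varying $a$ in its class shows that $\tr(\pi^{-c}\Oo_F)\subset\Oo_{F_0}$, so $c\le d$. By Lemma \ref{lem:norm}(1) we may take $\Nm u=1$. The isometry that fixes $w^\perp$ and sends $w$ to $uw$ carries $L^\sharp$ to $L'^\sharp$.
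\end{proof}

\begin{lemma}\label{lem:support}
Suppose that $P$ satisfies $\Sigma_r=0$ for all $\Lf$ and all $r\ge1$. Then $P(L)=0$ unless $\fn(L^\sharp)\subset\Oo_{F_0}$. In particular $P$ is supported on finitely many classes.
\end{lemma}
\begin{proof}
If $\fn(L)\subset\Oo_{F_0}$, then $h(L,L)\subset\delta^{-1}\Oo_F$. Isometry classes of nonsingular Gram matrices are open. So the support of $P$ contains finitely many classes of each volume.

Among those of a given volume, choose $L$ with $\fn(L^\sharp)=(\pi_0^{-r})$ maximal. Take $w$ and $\Lf$ as in Lemma \ref{lem:shell}. Then $\pr L=\bW_r$, and that lemma shows that $\Sigma_r$ is a positive multiple of $P(L)$. Hence $r\le0$. The two conditions on norms bound the volume from both sides, which gives finiteness.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $P$ be a function on isometry classes of integral lattices of full rank in the spaces $\bV\perp\cU_F^k$, $k\ge0$. Suppose that in each space $\Sigma_r=0$ for $r\ge1$ and (B) holds. Suppose also that $P(L\perp\cU)=P(L)$ when $L$ is not unimodular. Then $P$ vanishes on all lattices that are not unimodular.
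\end{proposition}
\begin{proof}
Unimodular lattices occur in none of the hypotheses, so we may set $P$ equal to zero on them. Assume $P\ne0$.

Let $L$ have minimal volume in the support of $P$ in one of the spaces. Let $\Lf\subset L$ be primitive of corank one and type at least $2$, and write $\pr L=\bW_{-r}$. An integral lattice $L'$ with $L'\cap\bW=\bW_r$ has $\pr L'\subset\bW_{-r}$. By minimality, (B) therefore reads
\begin{equation}\label{eq:positive}
\sum_{\substack{L'\cap\Lf_F=\Lf\\ \vol L'=\vol L}}\bigl(1_{\bW_r\subset L'}+\vol L\bigr)P(L')=0 .
\end{equation}
So the nonzero terms cannot all be isometric to $L$.

Among the lattices of minimal volume in this space, choose $L$ with $\fn(L^\sharp)$ maximal. If $L$ had type at least $3$, then every primitive $\Lf$ would have type at least $2$, and Lemma \ref{lem:shell} would contradict \eqref{eq:positive}. So $L^\sharp/L$ is generated by two elements. It is killed by $\delta$, by Lemma \ref{lem:support}. Hence $\vol L\ge q^{-d}$, a bound independent of $k$.

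We may therefore choose $L_1$ in the support with minimal volume over all $k$. Subject to this, we take $\fn(L_1)+\tr\Oo_F$ maximal. Put
\[
L=L_1\perp\cU,\qquad u=e_1+\beta e_2,\qquad \Lf=L_1\perp\Oo_Fu,
\]
where $\beta\in\Oo_F$ and $Q(u)=\tr\beta$ is nonzero and very small. Then $\Lf$ has type at least $2$. Let $L'=\Lf+\Oo_Fv$ give a nonzero term of \eqref{eq:positive}. We show that $L'\cong L$, which is the desired contradiction.

The integral Gram matrices of a given size and volume form a compact open set, in which isometry classes are open. So if $Q(u)$ is small enough, replacing that entry by $0$ does not change the class of any such $L'$. After this change, $\det L'=-\Nm h(u,v)\cdot\det L_1$. Thus $h(u,v)$ is a unit, and we may take it to be $1$. By maximality, $Q(v)\in\fn(L_1)+\tr\Oo_F$. By Lemma \ref{lem:norm}(2), there is $y\in L_1$ with $Q(v)+Q(y)\in\tr\Oo_F$. Then $v'=v+y+au$ is isotropic for a suitable $a\in\Oo_F$. The vectors $u,v'$ span a copy of $\cU$. Its orthogonal complement in $L'$ is isometric to $(L'\cap u^\perp)/\Oo_Fu\cong L_1$.
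\end{proof}

\section{Local densities and the Kudla--Rapoport conjecture}\label{sec:den}

\subsection{Three density polynomials}
Let $Y$ be a Hermitian space of dimension $m$. For a Schwartz function $\phi$ on $Y^n$ and $b\in\Herm_n(F)$, put
\[
G_\phi(b)=\int_{Y^n}\phi(x)\psi(\tr bT(x))\,dx .
\]
For nonsingular $b$, let $b^*=(\delta^2b)^{-1}$. Weil's formula for the Fourier transform of a quadratic character \cite{W} reads
\begin{equation}\label{eq:weil}
G_\phi(b)=\gamma^{mn}\chi(\det b)^m\chi(\det Y)^n\,|\det\delta b|^{-m/2}\,G_{\widehat\phi}(b^*).
\end{equation}
Here $|\pi|=q^{-1}$, and $\gamma$ is the Weil index of $\psi\circ\Nm$, so $\gamma^2=\chi(-1)$. We write $G_\Lambda$ for $G_\phi$ when $\phi\,dx$ is the Haar probability measure of $\Lambda^n$.

For $i=0,1,2$, let $\cH_i$ be the lattice spanned by two isotropic vectors with product $\delta^{i-1}$. Thus $\cH_0=\cH$, $\cH_1=\cU$ and $\cH_2\cong\cH^\sharp$. Integrating first over one of the two isotropic summands gives
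\[
G_{\cH_i}(b)=q^{-\mu(\delta^ib)},\qquad\mu(b)=\operatorname{length}\bigl((b\Oo_F^n+\Oo_F^n)/\Oo_F^n\bigr).
\]
Let $\alpha_i(L,X)$ be the inverse Fourier transform of $X^{\mu(\delta^ib)}G_M(b)$ at a Gram matrix of $L$. It is computed by pairing with the characteristic function of the class of $L$, which is compact and open. So it is a polynomial, and $\alpha_i(L,q^{-k})=\alpha(M\perp\cH_i^k,L)$. Here $L$ may have either sign.

An embedding of $L$ extends to a primitive embedding of a unique $L'\supset L$. As in \cite{CY}, a change of variables gives
\begin{equation}\label{eq:prim}
\alpha_i(L,X)=\sum_{L\subset L'}X^{2\operatorname{length}(L'/L)}\beta_i(L',X),
\end{equation}
where $\beta_i$ is the density polynomial of primitive embeddings. For the same reason, if $\Lambda$ has rank $n$, then $\alpha(\Lambda,L)/\alpha(\Lambda,\Lambda)$ counts the lattices $L'\supset L$ isometric to $\Lambda$. In particular $\beta_i(L,1)$ equals $\alpha(M,M)$ if $L\cong M$, and $0$ otherwise.

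A prime on a polynomial will denote $-\partial/\partial X$ at $X=1$. For $L\subset\bV$, put $P_i(L)=\beta_i'(L)/\alpha(M,M)$. Then
\begin{equation}\label{eq:sumP}
\frac{\alpha_i'(L)}{\alpha(M,M)}=\sum_{L\subset L'}P_i(L').
\end{equation}
The functions $P_1$ and $P_2$ vanish unless $L$ is integral. The function $P_0$ vanishes unless $\fn(L)\subset\Oo_{F_0}$.

\subsection{The relations (A) and (B)}
Let $\Gamma$ be a lattice of rank $2k+1$, with the self-dual measure. The density of $Q|_\Gamma$ at $s\in F_0^\times$ depends only on $r=\val s$ and $\chi(s)$. We write it as $a_r(\Gamma)+\chi(\Gamma)\chi(s)b_r(\Gamma)$.

\begin{lemma}\label{lem:recip}
With $X=q^{-k}$,
\[
a_r(\Gamma)-a_{r-1}(\Gamma)=q^r\vol(\Gamma)X^{2r-d}\bigl(b_{-r}(\Gamma^\sharp)-X^2b_{-r-1}(\Gamma^\sharp)\bigr).
\]
\end{lemma}
\begin{proof}
Take $n=1$ and $\phi=1_\Gamma$ in \eqref{eq:weil}, and average over $\val b=-r$. The factor $|\delta b|^{-m/2}$ equals $q^{d/2-r}X^{2r-d}$. The average of $\chi(b)\psi(s/\delta^2b)$ is a Gauss sum. It vanishes unless $\val s=-r$, and then it is $\chi(s)$ times a fixed constant. We obtain
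\[
\sum_{l\ge r}q^{-l}\bigl(a_l(\Gamma)-a_{l-1}(\Gamma)\bigr)=c\,\vol(\Gamma)X^{2r-d}\,b_{-r}(\Gamma^\sharp),
\]
with $c$ independent of $\Gamma$, $k$ and $r$. For a unimodular lattice of rank one, $a_l=b_l=1_{l\ge0}$, so $c=1$. Now subtract the identity for $r+1$ from the one for $r$.
\end{proof}

\begin{proposition}\label{prop:anAB}
The functions $P_0$ and $P_1$ satisfy (A), and $P_1$ satisfies (B).
\end{proposition}
\begin{proof}
Let $i\in\{0,1\}$ and $M_k=M\perp\cH_i^k$. For $s\in F_0^\times$, form the space $\Lf_F\perp Fx_s$ with $Q(x_s)=s$. Put $\eta(s)=1$ if it is isometric to $M_F$, and $\eta(s)=-1$ if it is isometric to $\bV$. For $y\in\Lf_F$, let $\Phi(y,s)$ be the part of the sum \eqref{eq:prim} for $L=\Lf+\Oo_F(y+x_s)$ in which $L'\cap\Lf_F=\Lf$. With $r=\val s$, define polynomials in $X$ by
\[
\Phi(0,s)=A_r+\eta(s)B_r,\qquad\sum_{y\in\Lf_F/\Lf}\Phi(y,s)=A^\sharp_r+\eta(s)B^\sharp_r .
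\]
Differentiate with $\eta(s)=-1$. As in \eqref{eq:f} and \eqref{eq:partial}, we get
\begin{equation}\label{eq:sigmas}
(A_r-B_r)'=\alpha(M,M)\sum_{l\le r}\Sigma'_l,\qquad(A^\sharp_r-B^\sharp_r)'=\alpha(M,M)\sum_{l\le r}\Sigma_l .
\end{equation}

Let $X=q^{-k}$. By Fubini's theorem, $\Phi(y,s)$ is an integral over the primitive isometric embeddings $\varphi:\Lf\to M_k$, for a measure independent of $y$ and $s$. The integrand is the density at $s$ of $Q$ on
\[
\{v\in\varphi(\Lf_F)^\perp:\varphi(y)+v\in M_k\}.
\]
As $y$ runs over $\Lf_F/\Lf$, these sets partition the projection of $M_k$. That projection is $\Gamma^\sharp$, where $\Gamma=M_k^\sharp\cap\varphi(\Lf_F)^\perp$. Also $\eta(s)=\chi(\Gamma)\chi(s)$. So $A_r^\sharp$ and $B_r^\sharp$ are the integrals of $a_r(\Gamma^\sharp)$ and $b_r(\Gamma^\sharp)$.

The lattice $\Gamma$ is integral, so $a_r(\Gamma)=b_r(\Gamma)=0$ for $r<0$. Lemma \ref{lem:recip}, applied to $\Gamma^\sharp$ and to $\Gamma$, gives the polynomial identities
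\[
A^\sharp_r=A^\sharp_{r-1},\qquad B^\sharp_r=X^2B^\sharp_{r-1}\qquad(r\ge1).
\]
Hence $\alpha(M,M)\Sigma_r=2B_0^\sharp(1)$ for $r\ge1$. At $X=1$ we have $A_0^\sharp-B_0^\sharp=0$. We also have $A_0^\sharp+B_0^\sharp=\alpha(M,M)\nu_M(\Lf)$, by \eqref{eq:pr} applied to unimodular lattices in $\Lf_F\perp W$. This proves (A).

For $i=1$ the lattice $M_k$ is unimodular. So $\vol\Gamma=\vol\Lf$, and $A_r$ and $B_r$ are the integrals of $a_r(\Gamma)$ and $b_r(\Gamma)$. If $\Lf$ has type at least $2$, all four polynomials vanish at $X=1$. Integrate Lemma \ref{lem:recip} for $(\Gamma,r)$ and for $(\Gamma^\sharp,-r)$, and differentiate. This gives
\begin{align*}
(A_r-A_{r-1})'&=q^r\vol(\Lf)\,(B^\sharp_{-r}-B^\sharp_{-r-1})',\\
(B_r-B_{r-1})'&=q^r\vol(\Lf)\,(A^\sharp_{-r}-A^\sharp_{-r-1})'.
\end{align*}
By \eqref{eq:sigmas}, the difference of these two identities is (B).
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

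\begin{proposition}\label{prop:explicit}
Let $\fn(M)=(\pi_0^j)$, and let $L\subset\bV$ be integral. If $L$ is not unimodular, then $P_1(L)=m_j(L)-m_{j+1}(L)$. If $L$ is unimodular and $n$ is odd, then $P_1(L)=d/2$.
\end{proposition}
\begin{proof}
Put $\zeta_k=\prod_{i=1}^k(1-q^{1-2i})$. Let $j=0$ or let $m$ be even. A random element of $\Herm_m^{(j)}$ is unimodular with probability $\zeta_{\lceil m/2\rceil}$, by the count of nonsingular symmetric and alternating matrices over $\mathbb F_q$ \cite{Ma}. Let $\sigma_m$ be the integral of the sign over the unimodular elements. For odd $m$, scaling by a unit that is not a norm gives $\sigma_m=0$. We claim that
\begin{equation}\label{eq:signed}
\sigma_{2k}=\zeta_k\,q^{-k(d-2j)} .
\end{equation}
Matrices whose first diagonal entry $a$ is a unit contribute zero, since splitting it off leaves a uniformly distributed matrix of odd size. Otherwise the rest of the first row must be primitive, which has probability $1-q^{1-2k}$. After a change of basis we split off a block $\left(\begin{smallmatrix}a&1\\1&c\end{smallmatrix}\right)$ of sign $\chi(1-ac)$, with a uniformly distributed complement. The average of this sign over $c\in(\pi_0^j)$ is $1$ if $a\in(\pi_0^{d-j})$, and $0$ otherwise. So $\sigma_{2k}=(1-q^{1-2k})q^{2j-d}\sigma_{2k-2}$, which proves \eqref{eq:signed}.

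Now let $L=L_0\perp L_1$ be integral of type $t$ and of either sign, with $T$ as in the introduction. Complete its Gram matrix at random to an element of $\Herm_{n+2k}(\Oo_F)$. Let $\zeta_kp_j(L)$ be the probability that the result is unimodular of sign $\chi(M)$ and has norm contained in $(\pi_0^j)$. It is zero unless $j\in J_n$ and $\fn(L)\subset(\pi_0^j)$, so assume both, and put $X=q^{-k}$.

The new diagonal entries lie in $(\pi_0^j)$ with probability $X^{2j}$. Split off $L_0$. The $t\times2k$ block next to $T$ must have rank $t$ modulo $\pi$, which has probability $\prod_{i=0}^{t-1}(1-q^iX^2)$. After a change of basis, we split off a block $\left(\begin{smallmatrix}T&1\\1&C\end{smallmatrix}\right)$ of sign $\chi(\det(1-TC))$. The matrix $C$ and the complement are independent and uniform in $\Herm_t^{(j)}$ and $\Herm_{2k-t}^{(j)}$. Since
\[
\zeta_{k-\lfloor t/2\rfloor}\prod_{i=0}^{t-1}(1-q^iX^2)=\zeta_k\prod_{0\le i<t/2}(1-q^{2i}X^2),
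\]
we obtain from \eqref{eq:signed} that
\begin{equation}\label{eq:pj}
p_j(L)=\tfrac12\bigl(X^{2j}+\chi(M)\chi(L_0)\,\mathfrak g_j(T)X^d\bigr)\prod_{0\le i<t/2}(1-q^{2i}X^2).
\end{equation}
Here $\mathfrak g_j(T)$ is to be read as $0$ for odd $t$ and as $1$ for $t=0$. Both sides vanish if $2k<t$.

By Lemma \ref{lem:norm}(3), the completion is isometric to $M\perp\cU^k$ with probability $\zeta_kp(L)$, where $p=p_j-p_{j+1}$. A random primitive $n$-tuple in $M\perp\cU^k$ is the beginning of a random basis. So for each $k$, $\beta_1(L,q^{-k})$ is proportional to $p(L)$ as a function of $L$. This gives the polynomial identity
\[
\beta_1(L,X)\,p(M)=\beta_1(M,X)\,p(L).
\]
At $X=1$ we have $p(M)=1$, and $p(L)=0$ for $L\subset\bV$. Hence $P_1(L)=p(L)'$. Finally, differentiate \eqref{eq:pj}, using $\chi(M)\chi(L_0)=-\chi(L_1)$ for even $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Consider $P_M-P_1$, together with the same difference for each $M\perp\cU^k$. By Propositions \ref{prop:AB}, \ref{prop:C}, \ref{prop:anAB} and \ref{prop:explicit}, it satisfies the hypotheses of Proposition \ref{prop:unique}. Therefore
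\begin{equation}\label{eq:PMP1}
P_M(L)=P_1(L)\qquad\text{if $L$ is not unimodular.}
\end{equation}
Propositions \ref{prop:explicit} and \ref{prop:C} now give the first formula. By \eqref{eq:signed}, every $j\in J_n$ occurs for some $M$, except $j=d/2$ when $\chi(M)=-1$. In that case $p_j=0$, so $m_j=0$. Summing over $M$ gives the second formula.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
It remains to compare $P_0$ with $P_1$.

\begin{proposition}\label{prop:dual}
For every lattice $\Lambda\subset\bV$ of rank $n$,
\[
(P_2-P_1)(\Lambda^\sharp)=(-1)^n\vol(\Lambda^\sharp)^n\,\frac{\alpha(\Lambda^\sharp,\Lambda^\sharp)}{\alpha(\Lambda,\Lambda)}\,(P_0-P_1)(\Lambda).
\]
\end{proposition}
\begin{proof}
Write $L^2(\Herm_n(F))=\mathcal L^+\oplus\mathcal L^-$, where $\mathcal L^\pm$ consists of the Fourier transforms of functions supported on matrices of sign $\pm1$. This is the $L^2$ form of the decomposition of the degenerate principal series in \cite{KS}. The operator
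\[
(\mathcal JG)(b)=\chi(\det b)^n|\det\delta b|^{-n/2}G(b^*)
\]
is unitary, because $b\mapsto b^*$ has Jacobian $|\det\delta b|^{-n}$. For $\dim Y=n$, formula \eqref{eq:weil} says that
\[
\mathcal JG_\phi=\gamma_0\,\chi(Y)^nG_{\widehat\phi},
\]
with $\gamma_0$ independent of $Y$. The $G_\phi$ with $\phi$ supported on bases of $Y$ are dense in $\mathcal L^{\chi(Y)}$. Each $G_{\widehat\phi}$ is the Fourier transform of a measure carried by matrices of sign $\chi(Y)$. So $\mathcal J$ preserves both summands.

Expanding the square gives $|G_M(b)|^2\le q^{-n\mu(\delta b)}$. The measure $q^{-n\mu(b)}db$ is finite, being the restriction to the big cell of a smooth measure on the compact Lagrangian Grassmannian of $\cH_F^n$. Hence $G_M\in\mathcal L^{\chi(M)}$. For $i=0,2$, put
\[
\Delta_i(b)=\bigl(\mu(\delta b)-\mu(\delta^ib)\bigr)G_M(b).
\]
The first factor is bounded, so $\Delta_i\in L^2$. It is the Fourier transform of $\alpha_i'-\alpha_1'$. From $\mu(c^{-1})=\mu(c)+\ord_\pi\det c$ we get
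\begin{equation}\label{eq:J}
\mathcal J\Delta_0=\gamma_0\,\chi(M)^n(\Delta_2-dn\,G_M).
\end{equation}

By Proposition \ref{prop:anAB} and Lemma \ref{lem:support}, $P_0-P_1$ is supported on finitely many classes. By \eqref{eq:sumP}, the component of $\Delta_0$ in $\mathcal L^{\chi(\bV)}$ is the finite sum over classes
\[
\alpha(M,M)\sum_\Lambda\frac{(P_0-P_1)(\Lambda)}{\alpha(\Lambda,\Lambda)}\,G_\Lambda .
\]
We have $\mathcal JG_\Lambda=\gamma_0\chi(\bV)^n\vol(\Lambda^\sharp)^nG_{\Lambda^\sharp}$. Project \eqref{eq:J} to $\mathcal L^{\chi(\bV)}$, which kills $G_M$. For $L\subset\bV$ we find
\[
\sum_{L\subset L'}(P_2-P_1)(L')=(-1)^n\sum_\Lambda\frac{(P_0-P_1)(\Lambda)}{\alpha(\Lambda,\Lambda)}\vol(\Lambda^\sharp)^n\alpha(\Lambda^\sharp,L).
\]
M\"obius inversion completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose first that $\Lambda^\sharp$ is not integral. Then Proposition \ref{prop:dual} and \eqref{eq:PMP1} give $P_0(\Lambda)=P_1(\Lambda)=P_M(\Lambda)$.

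Next let $\Lambda$ be unimodular. We claim that it does not embed in any $M\perp\cH_2^k$. A Gram matrix of vectors in $\cH_2^k$ has entries in $(\pi^d)$ and diagonal entries in $(\pi_0^d)$. It suffices to show that adding such a matrix does not change the sign of a unimodular matrix $S$. Put $C=S^{-1}$, and change one entry, with its conjugate, at a time. Adding $a$ in position $(i,i)$ multiplies the determinant by $1+aC_{ii}$. Adding $\beta$ in position $(i,l)$ multiplies it by $\Nm(1+\beta C_{li})-\Nm(\beta)C_{ii}C_{ll}$. Both factors are norms, since $\chi$ has conductor $\pi_0^d$. This proves the claim.

Thus $P_2(\Lambda)=0$, and Propositions \ref{prop:dual}, \ref{prop:explicit} and \ref{prop:C} give
\[
P_0(\Lambda)=(1-(-1)^n)P_1(\Lambda)=P_M(\Lambda).
\]

In the remaining case $\Lambda^\sharp\subsetneq\Lambda$, we have $P_M(\Lambda)=0$, and $P_0(\Lambda)=0$ unless $\Lambda\in\cR$. Summing over the lattices containing $L$, we obtain from \eqref{eq:sumP} that
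\[
\Int_M(L)=\frac{\alpha'(M,L)}{\alpha(M,M)}-\sum_{\Lambda\in\cR}P_0(\Lambda)\frac{\alpha(\Lambda,L)}{\alpha(\Lambda,\Lambda)} .
\]
The left side vanishes for $L\in\cR$, since such an $L$ is not integral. The matrix $\bigl(\alpha(\Lambda,L)/\alpha(\Lambda,\Lambda)\bigr)_{\Lambda,L\in\cR}$ is unitriangular when $\cR$ is ordered by volume. So the vanishing on $\cR$ determines the coefficients, and $c_\Lambda=-P_0(\Lambda)$.
\end{proof}

\end{document}
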